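\documentclass[a4paper,11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thechapter}{\Roman{chapter}}
\renewcommand{\thesection}{\arabic{chapter}.\arabic{section}}
\renewcommand{\theequation}{\arabic{chapter}.\arabic{equation}}
\renewcommand{\bibname}{References}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\def\Real{\mathbb R}\def\Co{\mathbb C}\def\AA{\mathbb A}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\fk{\mathfrak k}\def\fl{\mathfrak l}
\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fm{\mathfrak m}\def\fw{\mathfrak w}
\def\fr{\mathfrak r}\def\fp{\mathfrak p}\def\ft{\mathfrak t}\def\fs{\mathfrak s}
\def\fu{\mathfrak u}\def\ff{\mathfrak f}\def\so{\mathfrak{so}}\def\su{\mathfrak{su}}
\def\gl{\mathfrak{gl}}\def\fsl{\mathfrak{sl}}\def\hol{\mathfrak{hol}}
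\def\cR{\mathcal R}\def\cP{\mathcal P}\def\tW{\widetilde W}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}
\DeclareMathOperator{\spa}{span}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\tr}{tr}

\title{Holonomy groups of pseudo-Riemannian manifolds of index 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The connected holonomy groups of Riemannian and Lorentzian manifolds are known. For
index 2, classifications in arbitrary dimension have required an extra assumption, for
instance that the metric is pseudo-K\"ahlerian. We classify the holonomy algebras of all
pseudo-Riemannian manifolds of index 2.

Chapter I collects the notation and the known results that we use.

In Chapter II we find the weakly-irreducible not irreducible Berger subalgebras of
$\so(2,n+2)$.

In Chapter III we construct a metric for each of them. It follows that in index at most 2
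every Berger algebra is a holonomy algebra.

Chapter IV gives two applications. We realize a family of subalgebras of $\fu(1,n+1)$ that
the latest classification in the pseudo-K\"ahlerian case excludes, and we exhibit a Berger
algebra of index 5 that is not a holonomy algebra.
\end{abstract}

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

Let $(M,g)$ be a pseudo-Riemannian manifold of signature $(r,s)$, where the {\it index} $r$
counts the minus signs. Parallel transport around the loops based at a point gives a Lie
subgroup of $O(r,s)$, the {\it holonomy group}. Its Lie algebra, the {\it holonomy algebra},
determines the parallel tensor fields and distributions on the universal cover. One
therefore asks which subalgebras of $\so(r,s)$ occur. A necessary condition is that the
algebra be spanned by the values of its algebraic curvature tensors. Algebras with this
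property are called {\it Berger algebras}.

The theorem of H.~Wu \cite{Wu} reduces the question to {\it weakly-irreducible} algebras,
which have no non-zero proper non-degenerate invariant subspace. The irreducible ones go back
to M.~Berger \cite{Ber}. This settles the Riemannian case, where the last examples are due to
R.~Bryant \cite{Bry}. The Lorentzian case was solved by L.~B\'erard Bergery and A.~Ikemakhen
\cite{BI93}, T.~Leistner \cite{Le} and A.~S.~Galaev \cite{GL}.

For index 2 the following was known. Signature $(2,2)$ was treated in \cite{BI97,GT}, and
symmetric spaces in \cite{KO}. Ikemakhen \cite{Ik} studied weakly-irreducible algebras that
preserve an isotropic plane $P$ and contain $\Lambda^2P$. Galaev \cite{GN} showed that the
action of a holonomy algebra on $P^\perp/P$ can be any subalgebra of $\so(n)$, and he
classified the holonomy algebras of Einstein metrics with non-zero scalar curvature
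\cite{GE}. Cones were studied by D.~V.~Alekseevsky, V.~Cort\'es and Leistner \cite{ACL}. The
main theorem of Galaev's thesis \cite{G06} is a classification of the holonomy algebras
contained in $\fu(1,n+1)\subset\so(2,2n+2)$. He revised it in \cite{G19}, adding some algebras
and removing others. To our knowledge the general case of index 2 has remained open.

Here we solve the general case. In {\bf Chapter I} we fix the notation and quote the results
we need. In {\bf Chapter II} we prove that a weakly-irreducible not irreducible Berger
subalgebra of $\so(2,n+2)$ has the form
$$\g=\g_0+\fw_1+\dots+\fw_r,\qquad r\ge0 .$$
Each {\it block} $\fw_i$ is built from an irreducible Riemannian holonomy algebra and an
isotropic vector, as in the Lorentzian case. The {\it core} $\g_0$ belongs to one of four
types. The largest type consists of the subalgebras of
$$(\gl(2,\Real)\oplus\so(k))\ltimes(\Real^2\otimes\Real^k+\Lambda^2\Real^2)$$
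that contain $\Lambda^2\Real^2$ and satisfy one linear condition: their projection to $\so(k)$
lies in the span of the bivectors $y\wedge z$, where $(y,z)$ runs over their intersection with
$\Real^2\otimes\Real^k=\Real^k\oplus\Real^k$.

In {\bf Chapter III} we realize all these algebras. The result can be summarized as follows.

\medskip
{\it A weakly-irreducible not irreducible subalgebra of $\so(2,n+2)$ is a holonomy algebra if
and only if it is a sum of a core and blocks. An arbitrary subalgebra of $\so(r,s)$ with
$r\le2$ is a holonomy algebra if and only if it is a Berger algebra.}
\medskip

In {\bf Chapter IV} we return to the pseudo-K\"ahlerian case. It is asserted in \cite{G19}
that certain Berger subalgebras of $\fu(1,n+1)$ are not holonomy algebras. We show that they
are, and we write down a polynomial metric on $\Real^6$ for the smallest one. Then we give a
Berger subalgebra of $\so(5,15)$ that is not a holonomy algebra. So the second statement above
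needs a bound on the index. We do not know whether it holds for index 3 or 4.

Our list is not reduced modulo conjugacy, and it also contains holonomy algebras that are not
weakly-irreducible. The metrics are smooth. In general we do not claim that they are analytic
or complete.

\chapter{Preliminaries on holonomy algebras}

In Sections \ref{s11} and \ref{s12} we recall definitions and known theorems. In Section
\ref{s13} we describe the stabilizer of an isotropic subspace and its curvature tensors.

\section{Definitions and facts}\label{s11}

Manifolds are smooth and connected. Let $V$ be a pseudo-Euclidean space. We identify $\so(V)$
with $\Lambda^2V$ by $(a\wedge b)v=\la a,v\ra b-\la b,v\ra a$. Then
$[X,a\wedge b]=Xa\wedge b+a\wedge Xb$. If $p$ and $p'$ lie in an isotropic subspace, this gives
\begin{equation}\label{br}
[p\wedge a,p'\wedge b]=\la p,b\ra\,p'\wedge a-\la p',a\ra\,p\wedge b+\la a,b\ra\,p\wedge p'.
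\end{equation}

For a subalgebra $\g\subset\so(V)$ let $\cR(\g)$ be the $\g$-module of linear maps
$R:\Lambda^2V\to\g$ satisfying the Bianchi identity $R(a,b)c+R(b,c)a+R(c,a)b=0$. The algebra
$\g$ is a {\it Berger algebra} if the images of these maps span it. Every $R\in\cR(\g)$
satisfies
\begin{equation}\label{sym}
\la R(a,b)c,d\ra=\la R(c,d)a,b\ra .
\end{equation}
Hence $R(a,b)=0$ whenever $\la\g a,b\ra=0$. It also follows that the image of $R$ has a basis
$X_k$ such that, with $\eps_k=\pm1$,
\begin{equation}\label{diag}
R(a,b)=\sum_k\eps_k\la X_ka,b\ra X_k,\qquad \sum_k\eps_kX_k\wedge X_k=0\in\Lambda^4V .
\end{equation}
The second equality is equivalent to the Bianchi identity. In particular, a decomposable
bivector $a\wedge b\in\g$ lies in the image of an element of $\cR(\g)$.

By the Ambrose--Singer theorem \cite{AS}, the holonomy algebra at a point is spanned by the
parallel translates of the curvature operators. So it is a Berger algebra. A Berger algebra
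that preserves an orthogonal decomposition of $V$ into non-degenerate subspaces is a direct
sum of Berger algebras acting on the summands \cite[Section 1.1]{G06}.

\section{Results used in the proofs}\label{s12}

For $\fk\subset\so(F)$ let $\cP(\fk)$ be the space of linear maps $B:F\to\fk$ with
$$\la B(x)y,z\ra+\la B(y)z,x\ra+\la B(z)x,y\ra=0 .$$
If their images span $\fk$, then $\fk$ is a {\it weak-Berger algebra}. Suppose that such a
$\fk$ preserves an orthogonal decomposition $F=F_0\oplus F_1\oplus\dots\oplus F_s$, where it
annihilates $F_0$ and acts irreducibly and non-trivially on the other summands. The identity
shows that $B(F_i)$ annihilates $F_j$ for $j\ne i$. Therefore
\begin{equation}\label{split}
\fk=\fk_1\oplus\dots\oplus\fk_s,\qquad \fk_i\subset\so(F_i),\qquad B(F_i)\subset\fk_i,\qquad
B(F_0)=0 .
\end{equation}

\begin{theorem}[Leistner \cite{Le}]\label{TLe}
A subalgebra of $\so(n)$ is a weak-Berger algebra if and only if it is the holonomy algebra of
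a Riemannian manifold.
\end{theorem}

Berger subalgebras of $\so(n)$ and of $\so(1,n)$ are holonomy algebras; see \cite{Le,GL} and
\cite[Sections 1.2, 1.3]{G06}.

\begin{theorem}[Di Scala, Olmos \cite{DO}; Di Scala, Leistner \cite{DL}]\label{Tirr}
The algebra $\so(1,s)$ has no proper irreducible subalgebra. An irreducible subalgebra of
$\so(2,s)$ is conjugate to $\so(2,s)$, to one of $\fu(1,m)$, $\su(1,m)$,
$\so(2)\oplus\so(1,m)$ with $s=2m$, or to $\so(1,2)\subset\so(2,3)$.
\end{theorem}

We also use the following facts on algebraic Lie algebras \cite[\S7]{Bo}, \cite{Mo}. Let
$\hat\g$ be the smallest algebraic Lie algebra containing $\g\subset\so(V)$. It has the same
invariant subspaces as $\g$, and $[\hat\g,\hat\g]=[\g,\g]$. There is a decomposition
$\hat\g=\fr\ltimes\fu$, where $\fu$ is an ideal of nilpotent endomorphisms and $\fr$ is
algebraic and completely reducible on $V$. The algebra $\fr$ contains the elliptic and the
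hyperbolic part of each of its elements. These are the semisimple parts with imaginary and
with real eigenvalues in the real Jordan decomposition.

\section{The stabilizer of an isotropic subspace}\label{s13}

Let $V$ have index 2 and let $P\ne0$ be an isotropic subspace. Choose a decomposition
$V=P\oplus E\oplus Q$ with $Q$ isotropic and $E=(P\oplus Q)^\perp$. The space $E$ is Lorentzian
if $\dim P=1$ and Euclidean if $\dim P=2$. The stabilizer of $P$ is
$$\fp=(\gl(P)\oplus\so(E))\ltimes(P\wedge E+\fc),\qquad \gl(P)=P\wedge Q,\qquad
\fc=\Lambda^2P .$$
Accordingly we write $X=X_P+X_E+X_1+X_2$. The kernel of the homomorphism $X\mapsto X_E$ is
$P\wedge V$. To a subalgebra $\g\subset\fp$ we attach its projections
$$\fa\subset\gl(P),\qquad \h\subset\so(E),\qquad \fl\subset\gl(P)\oplus\so(E),\qquad
\tW\subset P\wedge E,$$
and the space $W=\g\cap(P\wedge E)\subset\tW$.

If $\dim P=2$, we fix dual bases $p_1,p_2$ of $P$ and $q_1,q_2$ of $Q$, and put
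$C=p_1\wedge p_2$. Define a linear map
$$\beta:S^2(P\wedge E)\to\so(E),\qquad \beta\big((p_1\wedge y+p_2\wedge z)^2\big)=y\wedge z .$$
For a subspace $U\subset P\wedge E$ we abbreviate $\beta(S^2U)$ to
$$\beta(U)=\spa\{y\wedge z\mid p_1\wedge y+p_2\wedge z\in U\}.$$
This space does not depend on the basis of $P$.

\begin{lem}\label{Lcurv}
Let $\g\subset\fp$ and let $R\in\cR(\g)$ be written as in \eqref{diag}. Then
\begin{itemize}
\item[1)] $R(P,P^\perp)=0$, $R(E,E)_P=0$ and $R(P,V)_E=0$;
\item[2)] for each $v\in V$ the map $E\ni e\mapsto R(v,e)_E$ belongs to $\cP(\h)$;
\item[3)] if $\dim P=2$, then $R(q_1,q_2)_E=\beta(S)$, where
$S=\sum\eps_k(X_k)_1^2\in S^2\tW$.
\end{itemize}
\end{lem}

\begin{proof}
1) The first equality holds because $\la\g P,P^\perp\ra=0$. The Bianchi identity then gives
$R(e,e')p=0$ for $e,e'\in E$ and $p\in P$. By \eqref{sym}, $\la R(p,v)e,e'\ra=0$.

2) We have $\la R(v,e)e',e''\ra=-\la R(e',e'')e,v\ra$, and the cyclic sum vanishes.

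3) Let $(X_k)_1=p_1\wedge y_k+p_2\wedge z_k$. The $E$-component of
$R(q_1,q_2)e=R(q_1,e)q_2-R(q_2,e)q_1$ is
$\sum\eps_k(\la y_k,e\ra z_k-\la z_k,e\ra y_k)=\beta(S)e$.
\end{proof}

\chapter{Weakly-irreducible not irreducible Berger subalgebras of $\so(2,n+2)$}

Section \ref{s21} contains the classification. In Section \ref{s22} we prove three lemmas, and
in Section \ref{s23} we derive the classification from them.

\section{Classification of the Berger algebras}\label{s21}

Let $V=\Real^{2,n+2}$, $n\ge0$. Consider an orthogonal decomposition
$$V=V_0\oplus F_1\oplus\dots\oplus F_r,\qquad r\ge0,$$
in which the $F_i$ are Euclidean, so that $V_0$ has index 2.

\medskip\noindent{\bf Definition.} A {\it core} is a subalgebra $\g_0\subset\so(V_0)$ of one of
the following types.
\begin{description}
\item[type 1.] $V_0=P\oplus E\oplus Q$ with $\dim P=2$, and
$$\g_0=\{Y+\psi(Y)\mid Y\in\fl\}+W+\fc .$$
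Here $\fl\subset\gl(P)\oplus\so(E)$ is a subalgebra, $W\subset P\wedge E$ is an
$\fl$-invariant subspace, $\psi:\fl\to P\wedge E$ is a linear map with
$\psi([Y,Y'])-[Y,\psi(Y')]+[Y',\psi(Y)]\in W$, and
\begin{equation}\label{key}
\pr_{\so(E)}\fl\subset\beta(W).
\end{equation}
In other words, $\g_0$ is any subalgebra with $\fc\subset\g_0\subset\fp$ that satisfies
\eqref{key}.
\item[type 2.] $\g_0=v_1\wedge U_1+\dots+v_m\wedge U_m$, $m\ge0$, where the $v_j$ are pairwise
non-proportional isotropic vectors and the $U_j\subset V_0$ are pairwise orthogonal subspaces
with $v_j\in U_j$.
\item[type 3.] $\g_0=\so(L)\ltimes(v\wedge U)$, where $v\neq0$ is isotropic, $L\subset v^\perp$
is a Lorentzian subspace of dimension at least 3, and $L\subset U\subset V_0$.
\item[type 4.] $V=V_0=P\oplus Q=\Real^{2,2}$, and $\g_0$ is $\gl(P)$, $\fsl(P)$ or
$\gl(1,\Co)\subset\gl(P)$.
\end{description}

\noindent{\bf Definition.} A {\it block} on $F_i$ is a subalgebra
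$$\fw_i=\{A+\ell_i\wedge\chi_i(A)\mid A\in\fk_i\}\ltimes(\ell_i\wedge F_i).$$
Here $\fk_i\subset\so(F_i)$ is a non-zero irreducible Riemannian holonomy algebra,
$\ell_i\in V_0$ is a non-zero isotropic vector, and $\chi_i:\fk_i\to V_0$ is a linear map
vanishing on $[\fk_i,\fk_i]$. The centre of $\fk_i$ has dimension at most 1, so $\chi_i$ has
rank at most 1.

\medskip
Given a core and a block on each $F_i$, put
\begin{equation}\label{form}
\g=\g_0+\fw_1+\dots+\fw_r
\end{equation}
and $\g_0^+=\g_0+\sum_i\ell_i\wedge\chi_i(\fk_i)$. Computing the brackets of the summands, one
sees that $\g$ is a subalgebra exactly when
\begin{equation}\label{comp}
\la\ell_i,\ell_j\ra=0,\qquad \g_0^+\ell_i\subset\Real\ell_i\quad\text{for all }i,j,\qquad
[\g_0^+,\g_0^+]\subset\g_0 .
\end{equation}

\begin{theorem}\label{TB}
A weakly-irreducible not irreducible subalgebra $\g\subset\so(2,n+2)$ is a Berger algebra if
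and only if it has the form \eqref{form} for a core and blocks satisfying \eqref{comp}.
\end{theorem}

\noindent{\bf Remark.} The blocks follow the pattern of the Lorentzian algebras of
\cite{BI93,Le}. Descriptions of subalgebras by cocycles, as in type 1, are standard in this
subject; compare \cite{ACL}. If $W=P\wedge E$, then \eqref{key} is no restriction, and type 1
includes the index 2 examples of \cite{GN}.

\section{Three lemmas}\label{s22}

The first lemma provides a convenient choice of $E$ and $Q$.

\begin{lem}\label{Lhull}
Suppose that $\g$ preserves an isotropic subspace $P\neq0$ and is completely reducible on
$P^\perp/P$, which is automatic if $\dim P=2$. Then $E$ and $Q$ can be chosen so that the
following holds.
\begin{itemize}
\item[1)] If $\fa$ is reducible on $P$, then $[\h,\tW]\subset W$.
\item[2)] If $\fa$ is irreducible on $P$, then $[\fl,\fl]\subset\g$ and $[\fl,\tW]\subset W$. If
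in addition $\dim P=2$ and $\fa\not\subset\fsl(P)$, then $\g=\fl+W+(\g\cap\fc)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\hat\g=\fr\ltimes\fu$ as in Section \ref{s12}. Then $[\fr,\g]$ and $[\fr,\fr]$ lie in
$\g$. Choose $\fr$-invariant complements $E$ of $P$ in $P^\perp$ and $Q'$ of $P$ in $E^\perp$.
Define $\sigma:Q'\to P$ by $\la\sigma q,q'\ra=\la q,q'\ra$ for $q'\in Q'$. The space
$Q=\{q-\frac12\sigma q\mid q\in Q'\}$ is isotropic and $\fr$-invariant, so
$\fr\subset\gl(P)\oplus\so(E)$. By Engel's theorem, $\fu$ acts trivially on every completely
reducible subquotient of $V$, in particular on $P^\perp/P$.

1) The $\fr$-component of $X\in\g$ is $Y+X_E$, where $Y\in\gl(P)$ preserves a line of the plane
$P$ and so has real eigenvalues. The elliptic part of $Y+X_E$ is $X_E$. Hence $\h\subset\fr$,
and for $A\in\h$ we get $[A,X_1]=[A,X]-[A,X_E]\in\g$.

2) Now $\fu$ also acts trivially on $P$, so $\fl\subset\fr$. For $Y\in\fl$ and $X\in\g$ we get
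$$[Y,X_1]+(\tr Y_P)X_2=[Y,X]-[Y,X_P+X_E]\in\g .$$
This proves the claim if $\dim P=1$ or $\fa\subset\fsl(P)$. Otherwise $\fa=\gl(P)$, or
$\fa\subset\gl(1,\Co)$ contains an element with non-zero real part. In both cases $\id_P$ is
the hyperbolic part of an element of $\fl$, so it normalizes $\g$. It acts on
$\gl(P)\oplus\so(E)$, $P\wedge E$ and $\fc$ with eigenvalues $0$, $1$ and $2$. Thus
$\g=\fl+W+(\g\cap\fc)$.
\end{proof}

The second lemma splits off the blocks.

\begin{lem}\label{Lblock}
Let $V=V_0\oplus F_1\oplus\dots\oplus F_r$ be as in Section \ref{s21}, let $\ell_i\in V_0$ be
non-zero isotropic vectors, and put $\ft=\sum\ell_i\wedge F_i$. Let $\g$ be a Berger algebra
with
$$\ft\subset\g\subset\so(V_0)+\so(F_1)+\dots+\so(F_r)+\ft ,$$
whose projection $\fk_i$ to each $\so(F_i)$ is a non-zero irreducible subalgebra. Then
$\g_0=\g\cap\so(V_0)$ is a Berger algebra, and $\g=\g_0+\fw_1+\dots+\fw_r$ with blocks $\fw_i$
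built from $\fk_i$ and $\ell_i$.
\end{lem}

\begin{proof}
Let $R\in\cR(\g)$. Fix $i$, write $F=F_i$, $\ell=\ell_i$, $V'=F^\perp$, and choose $q\in V_0$
with $\la\ell,q\ra=1$. Since $\g F\subset F+\Real\ell$, we have $R(a,f)=\la\ell,a\ra R(q,f)$
for $a\in V'$ and $f\in F$. For $a,b\in V'$ the Bianchi identity gives
\begin{equation}\label{blk}
R(a,b)f=R(q,f)\big(\la\ell,a\ra b-\la\ell,b\ra a\big).
\end{equation}
The vector in brackets lies in $V'\cap\ell^\perp$, so the right side is orthogonal to $F$. Thus
$R(V',V')$ has no $\so(F)$-component. By \eqref{sym}, $R(F,F)$ has no $\so(V')$-component. If
$a,b\in V'\cap\ell^\perp$, then \eqref{blk} and \eqref{sym} give $\la R(q,f)a,b\ra=0$. So the
$\so(V')$-component of $R(q,f)$ lies in $\ell\wedge V'$. Altogether
$R(V,F)\subset\so(F)+\ell\wedge V$.

Put $\g_i=\g\cap(\so(F_i)+\ell_i\wedge V_0)$. Since $\ft\subset\g$, we have shown that
$$R(V,F_i)\subset\g_i+\ft,\qquad R(V_0,V_0)\subset\g_0+\ft .$$
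The $\g_0$-component of the restriction of $R$ to $V_0$ belongs to $\cR(\g_0)$. Let
$\mathfrak b$ be the span of the images of these components. As $\g$ is a Berger algebra,
$\g=\mathfrak b+\sum\g_i+\ft$. It follows that $\g_0=\mathfrak b+\sum(\g\cap\ell_i\wedge V_0)$.
The elements of $\ell_i\wedge V_0$ are decomposable, so $\g_0$ is a Berger algebra.

The algebra $\fk_i$ is spanned by the images of the maps $f\mapsto\pr_{\so(F_i)}R(v,f)$. These
belong to $\cP(\fk_i)$ by the computation in Lemma \ref{Lcurv}, 2). By Theorem \ref{TLe},
$\fk_i$ is a Riemannian holonomy algebra. The subalgebra $\g_i$ projects onto $\fk_i$. By
\eqref{br}, the second derived algebra of $\ell_i\wedge V_0$ is zero. Hence the second derived
algebra of $\g_i$ is the semisimple algebra $[\fk_i,\fk_i]$, which therefore lies in $\g$.
Lifting the centre of $\fk_i$ to $\g_i$, we obtain $\chi_i$.
\end{proof}

The third lemma describes the cores that do not contain $\fc$.

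\begin{lem}\label{Lcore}
Let $P$ be an isotropic plane in a space $V$ of index 2. Let $\g\subset P\wedge V$ be a Berger
algebra that preserves a line of $P$ and does not contain $\fc$. Then $\g$ is a core of type 2,
or a core of type 1 with respect to another isotropic plane.
\end{lem}

\begin{proof}
We use throughout that $\la a,a\ra>0$ for $a\in P^\perp\setminus P$. Given a basis $p_1,p_2$ of
$P$ and $X=p_1\wedge a+p_2\wedge b$, let $\lambda(X),\mu(X)\in V/P$ be the classes of $a$ and
$b$. They determine $X$ modulo $\fc$. The second equality of \eqref{diag} becomes
$\sum\eps_k\lambda(X_k)\wedge\mu(X_k)=0$. Cartan's lemma then gives:
\begin{itemize}
\item[$(*)$] if $\lambda$ is injective on $\g$, then the image $\fm$ of any $R\in\cR(\g)$ has an
endomorphism $\Phi$ such that $\mu=\lambda\circ\Phi$ on $\fm$.
\end{itemize}

{\bf Case 1.} {\it $\fa$ contains no non-zero nilpotent element.} Being triangular, $\fa$ is
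then commutative. So the image of any element of $\fa\otimes\Co$ is $\fa$-invariant.

Let $p\wedge a$ and $p'\wedge b$ be non-zero elements of $\g$, where $p,p'$ is a basis of $P$.
Then $a,b\notin P$. We claim that
\begin{equation}\label{orth}
\la p',a\ra=\la p,b\ra=\la a,b\ra=0 .
\end{equation}
Suppose that $\la p',a\ra\ne0$. Then $p\wedge a$ does not preserve $\Real p'$. So $\Real p'$ is
not the image of $(p'\wedge b)|_P$, and hence $b\in P^\perp$. By \eqref{br},
$$[[p\wedge a,p'\wedge b],p'\wedge b]=-\la p',a\ra\la b,b\ra\,p\wedge p'\ne0,$$
which contradicts $\fc\not\subset\g$. Thus $\la p',a\ra=0$, and likewise $\la p,b\ra=0$. Now
\eqref{br} gives $\la a,b\ra=0$.

For $0\ne p\in P$ let $U_p=\{a\mid p\wedge a\in\g\}$. By \eqref{orth}, the spaces
$U_p\neq\Real p$ belonging to different lines are orthogonal. If there are at least three of
them, they lie in $P^\perp$ and define non-zero pairwise orthogonal subspaces of $P^\perp/P$.
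So there are finitely many. Choose the basis so that $U_{p_2}=\Real p_2$. Then $\lambda$ is
injective on $\g$ and $(*)$ applies. An eigenvector of $\Phi$ with eigenvalue $t$ has the form
$X=p\wedge a$ with $p=p_1+tp_2$. It remains to show that $\Phi$ is diagonalizable over $\Real$,
because then $\g=\sum p\wedge U_p$ is of type 2.

Suppose that $t\notin\Real$, and work in the complexification. If $a\perp P$, then
$[X,\bar X]=\la a,\bar a\ra\,p\wedge\bar p\ne0$, which is impossible. Otherwise $X|_P$ has rank
one and image $\Co p$. Then $\fa$ preserves $\Co p$, $\Co\bar p$ and a real line, so it consists
of scalars. This is also impossible.

Suppose that $t\in\Real$ and $\Phi X'=tX'+X$ for some $X'\in\fm$. Then
$X'=p\wedge a'+p_2\wedge a$ for some $a'$. If $a\perp P$, then
$[X,X']=\la p,a'\ra X+\la a,a\ra\,p\wedge p_2$, and $\fc\subset\g$. Otherwise $X|_P$ is not
nilpotent and has image $\Real p$. So $\la a,p\ra\ne0$ and $\Real p$ is $\fa$-invariant. But
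$X'p=-\la a',p\ra p-\la a,p\ra p_2\notin\Real p$. This finishes Case 1.

\medskip
{\bf Case 2.} {\it $\fa$ contains a non-zero nilpotent element.} Choose the basis and $X\in\g$
so that $Xp_1=0$ and $Xp_2=-p_1$. Then
$$X=p_1\wedge y+p_2\wedge e,\qquad \la y,p_1\ra=0,\quad \la y,p_2\ra=1,\quad e\in P^\perp .$$
The invariant line is $\Real p_1$, so every $Y=p_1\wedge a+p_2\wedge b\in\g$ has $b\perp p_1$.

{\bf Subcase 2.1.} $e\in P$. Changing $y$, we may assume that $X=p_1\wedge y$. The space
$U=\{a\in p_1^\perp\mid p_1\wedge a\in\g\}$ is $\g$-invariant. It contains $p_1$ and $y$, but
not $p_2$. If $\g\subset p_1\wedge V$, then $\g$ is of type 2.

Otherwise consider any $Y=p_1\wedge a+p_2\wedge b\in\g$ with $b\notin P$. Adding a multiple of
$p_2$ to $b$, we may assume that $b\perp y$. Modulo $p_1$ we have
$$Yy\equiv b,\qquad Yb\equiv\la p_2,b\ra b-\la b,b\ra p_2 .$$
Hence $b\in U$ and $\la b,b\ra=0$. In particular $b\notin P^\perp$, that is,
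$\la p_2,b\ra\ne0$. So the linear form $Y\mapsto\la p_2,\mu(Y)\ra$ on $\g$ has kernel
$\g\cap(p_1\wedge V)$. Fixing one such $Y$, we get $\g\subset p_1\wedge V+\Real\,p_2\wedge b$.
The plane $P'=\spa\{p_1,b\}$ is isotropic and $\Lambda^2P'\subset\g\subset P'\wedge V$. Thus
$\g$ is of type 1 with respect to $P'$, the left side of \eqref{key} being zero.

{\bf Subcase 2.2.} $e\notin P$. We show that this cannot happen. First let
$Y=p_1\wedge a+p_2\wedge b\in\g$ annihilate $P$, so that $a,b\in P^\perp$. Then
$$[X,Y]=-p_1\wedge b+(\la y,b\ra-\la e,a\ra)C,\qquad [[X,Y],Y]=-\la b,b\ra C .$$
Hence $b\in P$. We may then take $b=0$, and we get $\la e,a\ra=0$. So the elements of $\g$
annihilating $P$ form a space $p_1\wedge T$ with $T\subset P^\perp\cap e^\perp$. Denote classes
in $V/P$ by a bar. The vectors $\bar y$ and $\bar e$ are linearly independent modulo $\bar T$.

Now let $Y=p_1\wedge a+p_2\wedge b\in\g$ be arbitrary, and put $d_1=\la a,p_1\ra$,
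$d_2=\la b,p_2\ra$. We compute
$$[Y,X]|_P=(d_2-d_1)X|_P,\qquad \mu([Y,X])=-d_2\bar e .$$
Therefore $[Y,X]-(d_2-d_1)X\in p_1\wedge T$, and applying $\mu$ gives $d_1=2d_2$. With
$\g_1=\Real X+p_1\wedge T$, this yields
$$\lambda(Y)\perp p_1\iff\mu(Y)\perp p_2\iff Y\in\g_1 .$$
The map $\lambda$ is injective on $\g_1$, hence on $\g$, and $(*)$ applies.

Since $\lambda(\Phi\fm)=\mu(\fm)\perp p_1$, we have $\Phi\fm\subset\g_1$. Thus
$\mu(\fm)\subset\Real\bar y+\bar T$. On the other hand $\mu(\g_1)=\Real\bar e$. So $\mu$
vanishes on $\fm\cap\g_1$, that is, $\fm\cap\g_1\subset p_1\wedge T$. It follows that
$\mu(\fm)=\lambda(\Phi\fm)\subset\bar T$ is orthogonal to $p_2$. Hence $\fm\subset\g_1$, and so
$\fm\subset p_1\wedge T$. This holds for all $R\in\cR(\g)$, while $X\notin p_1\wedge T$. So $\g$
is not a Berger algebra, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{TB}}\label{s23}

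That the algebras \eqref{form} are Berger algebras will follow from Theorem \ref{TM}.
Conversely, let $\g$ be a weakly-irreducible not irreducible Berger algebra. It preserves a
degenerate subspace and hence its radical, an isotropic line or plane $P$. It suffices to write
$\g$ in the form \eqref{form}, since \eqref{comp} then holds automatically. We shall use the
following consequence of weak irreducibility.
\begin{itemize}
\item[$(**)$] If $E'\subset E$ is a non-zero non-degenerate $\h$-invariant subspace, then $\tW$
has non-zero orthogonal projection to $P\wedge E'$.
\end{itemize}
Indeed, otherwise $E'$ would be $\g$-invariant.

\medskip
{\bf Case 1. $\g$ preserves no isotropic plane.} Then $P=\Real p$, and $\h$ preserves no
isotropic line of the Lorentzian space $E$. So all $\h$-invariant subspaces of $E$ are
non-degenerate, and we choose $E$ and $Q$ by Lemma \ref{Lhull}. By Lemma \ref{Lcurv}, $\h$ is a
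weak-Berger algebra. Decompose $E=E_0\oplus E_1\oplus\dots\oplus E_s$ and
$\h=\h_1\oplus\dots\oplus\h_s$ as in \eqref{split}.

The algebra $\gl(P)$ acts on $p\wedge E$ by scalars. So $[\fl,\tW]\subset W$ implies that $W$ and
$\tW$ are $\h$-invariant and that $\h$ acts on $\tW/W$ by scalars. The $\h$-modules $E_i$,
$i\ge1$, are irreducible, non-trivial and pairwise non-isomorphic. By $(**)$,
$p\wedge E_i\subset\tW$, and therefore $p\wedge E_i\subset W$.

Apply Lemma \ref{Lblock}, taking as the $F_i$ the Euclidean spaces among $E_1,\dots,E_s$. If all
of them are Euclidean, then $\g_0\subset p\wedge V_0$ is of type 2. Otherwise exactly one of
them, say $L$, is Lorentzian, and $\dim L\ge3$. By Theorem \ref{Tirr} the corresponding ideal of
$\h$ is $\so(L)$, and $\so(L)\subset[\h,\h]=[\fl,\fl]\subset\g$. Since
$$\so(L)+p\wedge L\subset\g_0\subset\so(L)+p\wedge V_0,$$
the algebra $\g_0$ is of type 3.

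\medskip
{\bf Case 2. $\g$ preserves an isotropic plane $P$.} Choose $E$ and $Q$ by Lemma \ref{Lhull}.
Put
$$\fk=\spa\{R(v,e)_E\mid R\in\cR(\g),\ v\in V,\ e\in E\}.$$
By Lemma \ref{Lcurv}, $\fk$ is a weak-Berger algebra, and $\h$ is spanned by $\fk$ and the
elements $R(q_1,q_2)_E$. Moreover $\fk$ is an ideal of $\h$, because $\cR(\g)$ is a $\g$-module,
$\g E\subset P^\perp$ and $R(V,P)_E=0$. Decompose
$$E=E_0\oplus E_1\oplus\dots\oplus E_s,\qquad \fk=\fk_1\oplus\dots\oplus\fk_s$$
as in \eqref{split}. Then $R(v,E_i)_E\subset\fk_i$ and $R(v,E_0)_E=0$. The orthogonal complement
of $\fk$ in $\h$ commutes with $\fk$, so $\h$ preserves each $E_i$. Let $\pi_i$ denote the
projections $E\to E_i$ and $P\wedge E\to P\wedge E_i$. We need two facts.

\smallskip
(A) {\it If $\fc\not\subset\g$, then $\h$ annihilates $E_0$.} Let $e,e'\in E_0$. Then
$R(e,e')_P=0$, and $\la R(e,e')v,f\ra=\la R(v,f)e,e'\ra=0$ for all $v\in V$, $f\in E$. Hence
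$R(e,e')\in\g\cap\fc=0$. By \eqref{sym}, $\la R(a,b)e,e'\ra=0$ for all $a,b\in V$, and (A)
follows.

\smallskip
(B) {\it Let $i\ge1$ and let $U\neq0$ be a $\fk_i$-invariant subspace of $P\wedge E_i$. Then
either $U=p\wedge E_i$ for some $p\in P$, or $\fk_i\subset\beta(U)$ and $[U,U]=\fc$.} This is
clear if $U$ is $P\wedge E_i$ or $p_2\wedge E_i$. Otherwise
$U=\{p_1\wedge y+p_2\wedge Ty\mid y\in E_i\}$, where $T$ commutes with $\fk_i$. By Schur's lemma,
either $T$ is a scalar, which gives the first alternative, or $T=a+bI$ with $b\ne0$ and an
orthogonal complex structure $I$ commuting with $\fk_i$. In the latter case
$\beta(U)=\spa\{y\wedge Iy\}=\fu(E_i,I)\supset\fk_i$. The bracket of the elements of $U$ given
by $y$ and $y'$ is $2b\la y,Iy'\ra C$. This proves (B).

\smallskip
An irreducible subalgebra of $\gl(2,\Real)$ contains $\fsl(2,\Real)$ or lies in a copy of
$\gl(1,\Co)$. This leaves three subcases.

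\medskip
{\bf Subcase 2.1.} {\it $\fa$ is reducible.} Here $[\h,\tW]\subset W\subset\tW$. For $i\ge1$ the
space $W_i=\pi_i\tW=[\fk_i,\tW]$ lies in $W$, and it is non-zero by $(**)$. Call $i$ {\it thin}
if $W_i=\ell_i\wedge E_i$ for some $\ell_i\in P$. Apply Lemma \ref{Lblock} with the thin $E_i$
as the spaces $F_i$. We obtain $\g=\g_0+\sum\fw_i$, where $\g_0$ is a Berger algebra on
$V_0=P\oplus E'\oplus Q$, and $E'$ is the sum of $E_0$ and the remaining $E_i$.

Let $\h_0$ be the projection of $\g_0$ to $\so(E')$. The blocks project to zero in $\so(E')$. So
$\h_0$ is contained in $\h$ and equals the restriction of $\h$ to $E'$. It is spanned by the
$\fk_i$ with $i$ not thin and by the restrictions $R(q_1,q_2)_E|_{E'}$.

Suppose that $\fc\subset\g$, and put $W'=\g_0\cap(P\wedge E')$. If $i$ is not thin, then
$\fk_i\subset\beta(W_i)\subset\beta(W')$ by (B). Let $\pi$ be the orthogonal projection of $E$
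onto $\h_0E$. Then $\pi\tW=[\h_0,\tW]\subset W'$. By Lemma \ref{Lcurv}, 3),
$$R(q_1,q_2)_E|_{E'}=\pi\,R(q_1,q_2)_E\,\pi\in\beta(\pi\tW)\subset\beta(W').$$
Thus $\g_0$ is of type 1.

Suppose that $\fc\not\subset\g$. By (B) every $i\ge1$ is thin, and by (A) $\h_0=0$. So
$\g_0\subset P\wedge V_0$. By Lemma \ref{Lcore}, $\g_0$ is of type 1 or 2.

\medskip
{\bf Subcase 2.2.} $\fsl(P)\subset\fa$. A Levi subalgebra of $\fl$ has an ideal mapping
isomorphically onto $\fsl(P)$, and this ideal maps trivially to the compact algebra $\so(E)$.
Hence $\fsl(P)\subset[\fl,\fl]\subset\g$. It follows that $\tW=W=P\wedge E'$ for an
$\h$-invariant subspace $E'$, and $E'=E$ by $(**)$. If $\fc\subset\g$, then $\g$ is of type 1,
since $\beta(W)=\so(E)$. Otherwise $E=0$, and Lemma \ref{Lhull}, 2) shows that $\g$ is $\fsl(P)$
or $\gl(P)$.

\medskip
{\bf Subcase 2.3.} {\it $\fa\subset\gl(1,\Co)=\Real\id_P\oplus\Real J$ and
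$\fa\not\subset\Real\id_P$}, where $J\in\gl(P)$ and $J^2=-1$ on $P\oplus Q$. We regard $Q$ as a
complex line. For $e\in E$ the $Q$-component of the Bianchi identity reads
$R(q,e)_P\,q'=R(q',e)_P\,q$. Hence the complex number by which $R(q,e)_P$ acts on $Q$ depends
complex-linearly on $q$. In particular,
\begin{equation}\label{cl}
R(Jq,e)_P\,q'=R(q,e)_P\,Jq',\qquad\text{and}\qquad R(V,E)_P=0\ \text{ if }\dim\fa=1 .
\end{equation}
We claim that for each $i\ge1$ there is a non-zero $\fk_i$-invariant subspace
$W_i\subset W\cap(P\wedge E_i)$ that is not of the form $p\wedge E_i$.

Suppose first that $R(V,E_i)_P=0$ for all $R$. Then $\fk_i\subset\fl$. The space
$W_i=\pi_i\tW=[\fk_i,\tW]$ lies in $W$, is non-zero by $(**)$, and is $\fl$-invariant. It is not
of the form $p\wedge E_i$, since $\fa$ is irreducible.

Suppose now that $R(Q,E_i)_P\ne0$ for some $R$. Then $\fa=\gl(1,\Co)$ by \eqref{cl}, and $\tW=W$
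by Lemma \ref{Lhull}. By \eqref{sym}, the first equality of \eqref{cl} becomes
$[J,R(q',p)_1]=-R(Jq',p)_1$ for $p\in P$. So the elements $R(q',p)_1$ lie in the largest
$J$-invariant subspace $W^J=W\cap[J,W]$ of $W$. By \eqref{sym}, one of them has non-zero
projection to $P\wedge E_i$. The space $W^J$ is invariant under $\fl$ and $\gl(1,\Co)$, hence
under $\h$. So we may take the $J$-invariant space $W_i=[\fk_i,W^J]$. The claim is proved.

By (B) we conclude that $\fk\subset\beta(W)$, and that $\fc\subset\g$ unless $\fk=0$.

Let $\fc\subset\g$. To show that $\g$ is of type 1, we must check that
$A=R(q_1,q_2)_E=\beta(S)$ lies in $\beta(W)$. If $\fa\ne\Real J$, this holds because $\tW=W$.
Let $\fa=\Real J$. By \eqref{cl}, $\fk\subset\fl$, so $\pi_i\tW\subset W$ for $i\ge1$ and
$\pi_0W\subset W$. As $A$ preserves each $E_i$, we have $A=\sum_{i\ge0}\beta(S_i)$, where $S_i$
is the projection of $S$ to $S^2(P\wedge E_i)$. For $i\ge1$ we get $S_i\in S^2W$. The
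contraction of $S_0$ with $q\wedge e\in Q\wedge E_0$ is $\pi_0R(q,e)_1$. Here $R(q,e)_P=0$ and
$R(q,e)_E=0$, so $R(q,e)_1\in W$. Therefore $S_0\in S^2W$ as well, and $A\in\beta(W)$.

Let $\fc\not\subset\g$. Then $\fk=0$, and $\h=0$ by (A). So $\fl=\fa$, and $[\fl,\tW]\subset W$
shows that $\tW=W$ is $J$-invariant. Take a basis with $p_2=Jp_1$. For
$w=p_1\wedge y+p_2\wedge z$ we have $[w,[J,w]]=(\la y,y\ra+\la z,z\ra)C$. Hence $\tW=0$, and
$E=0$ by $(**)$. If $\dim\g=1$, a generator $X$ of $\g$ is invertible on $\Real^{2,2}$. Then
$X\wedge X\ne0$ and $\cR(\g)=0$, which is impossible. Thus $\fa=\gl(1,\Co)$, and
$\g=\gl(1,\Co)$ by Lemma \ref{Lhull}. This completes the proof. \qed

\chapter{The holonomy algebras and their metrics}

The results of this chapter are stated in Section \ref{s31}. Section \ref{s32} reduces the
construction of metrics to elementary pieces, and these are constructed in Section \ref{s33}.

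\section{Main results}\label{s31}

\begin{theorem}\label{TH}
A weakly-irreducible not irreducible subalgebra $\g\subset\so(2,n+2)$ is the holonomy algebra of
a pseudo-Riemannian manifold if and only if $\g=\g_0+\fw_1+\dots+\fw_r$ for a core $\g_0$ and
blocks $\fw_i$ satisfying \eqref{comp}.
\end{theorem}

Necessity was proved in Section \ref{s23}. Sufficiency is contained in the next theorem.

\begin{theorem}\label{TM}
Every subalgebra of the form \eqref{form} is the holonomy algebra of a smooth pseudo-Riemannian
manifold. If $r=0$ and the core is of type 1, one can take a metric with rational functions as
coefficients on an open subset of $\Real^{n+4}$.
\end{theorem}

\begin{corol}\label{CB}
A subalgebra of $\so(r,s)$ with $r\le2$ is a holonomy algebra if and only if it is a Berger
algebra.
\end{corol}

\section{Models and gluing}\label{s32}

Let $\g\subset\so(V)$ be a subalgebra and $G$ the corresponding connected group. A
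{\it $\g$-model} is a manifold $M$ with a $V$-valued coframe $\Theta$ and a $\g$-valued 1-form
$\omega$ such that
\begin{equation}\label{str}
d\Theta+\omega\wedge\Theta=0 .
\end{equation}
Then $\omega$ is the Levi-Civita connection form of the metric $\la\Theta,\Theta\ra$. We identify
the tangent spaces with $V$ by means of $\Theta$. Parallel transports lie in $G$. The holonomy
algebra $\hol_x$ lies in $\g$, and it contains the values at $x$ of the curvature form
$\Omega=d\omega+\omega\wedge\omega$. We call $x$ a {\it flat point} if $\omega$ vanishes near
$x$.

Let $\ff(\g)\subset\g$ be the span of the algebras $\hol_x$, taken over all flat points of all
$\g$-models. The next lemma adds up holonomy produced in separate regions. This idea is familiar
for connections with no condition on the torsion; compare \cite{HO}.

\begin{lem}\label{Lglue}
The space $\ff(\g)$ is an ideal of $\g$. It contains all values of $\Omega$ in every $\g$-model
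that has a flat point. If $\ff(\g)=\g$, then $\g$ is a holonomy algebra.
\end{lem}

\begin{proof}
For $h\in G$, the pair $(h\Theta,h\omega h^{-1})$ is a model together with $(\Theta,\omega)$. So
$\ff(\g)$ is $G$-invariant. The holonomy algebras at different points of a model are conjugate
under $G$, which gives the second statement.

For the third, it suffices to combine two models $M_1,M_2$ with flat points $x_1,x_2$ into a
model with a flat point $x$ such that $\hol_x\supset\hol_{x_1}+\hol_{x_2}$. Near $x_j$ the form
$\Theta$ is closed. So $\Theta=d\xi$ and $\omega=0$ on a coordinate ball
$B=\{|\xi|<3\delta\}$ centred at $x_j$, where $|\cdot|$ is an auxiliary Euclidean norm on $V$.
Let $t$ be a linear coordinate of norm one. Remove from $M_1$ and $M_2$, respectively, the
compact sets
$$K_1=\{|\xi|\le2\delta,\ t\ge\delta\}\cup\{|\xi|=2\delta,\ t\ge-\delta\},\qquad K_2=-K_1 .$$
Then identify the two copies of the slab $\{|\xi|<2\delta,\ |t|<\delta\}$. The boundary points of
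the slab that remain in $M_1$ have $t=-\delta$, and those that remain in $M_2$ have $t=\delta$.
So the result is a Hausdorff manifold. The forms $\Theta$ and $\omega$ agree on the slab, and
$x=x_1=x_2$ is a flat point.

The set $B\setminus K_j$ is connected and $\omega=0$ on $B$. Hence a path in $M_j$ from $x_j$ to a
point outside $B$ can be replaced by a path avoiding $K_j$ with the same parallel transport. So
the glued manifold is connected, and by the Ambrose--Singer theorem $\hol_x$ contains
$\hol_{x_j}$.
\end{proof}

Below, $\gamma$ is a smooth function of one variable that vanishes on $(-\infty,0]$, is not
identically zero, and is as small as required.

\begin{lem}\label{Ldec}
Every decomposable bivector $X\in\g$ belongs to $\ff(\g)$.
\end{lem}

\begin{proof}
Let $X\neq0$ and let $a,b$ span a complement of $\ker X$. On $\Real^2\times\ker X$, with
coordinates $(s,t,\xi)$, put
$$\Theta=a\,ds+(b+\gamma(s)Xa)\,dt+d\xi,\qquad \omega=\gamma'(s)X\,dt .$$
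For small $\gamma$ this is a coframe. Equation \eqref{str} holds, the points with $s<0$ are flat,
and $\Omega=\gamma''X\,ds\wedge dt$.
\end{proof}

\section{Proofs of Theorem \ref{TM} and Corollary \ref{CB}}\label{s33}

The core $\gl(1,\Co)$ of type 4 is the holonomy algebra of the symmetric space
$SO(3,\Co)/SO(2,\Co)$; see \cite[Section 4.2]{G06}. In all other cases we prove that
$\ff(\g)=\g$ and apply Lemma \ref{Lglue}. The cores of types 2 and 3, and the cores $\fsl(P)$ and
$\gl(P)$, are spanned by decomposable bivectors. They lie in $\ff(\g)$ by Lemma \ref{Ldec}. It
remains to treat the cores of type 1 and the blocks.

\medskip
{\bf Step 1. Cores of type 1.} We construct $\g_0$-models based on $V_0=P\oplus E\oplus Q$. Their
products with the flat space $F_1\oplus\dots\oplus F_r$ are $\g$-models. The construction was
suggested by the curvature tensors with prescribed $R(q_1,q_2)_E$ in \cite{GN}.

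Let $\Gamma:I\to\g_0$ be a smooth curve on an open interval, such that
$\rho(s)=1+\la p_2,\Gamma(s)q_1\ra$ never vanishes. On $I\times\Real$, with coordinates $(s,t)$,
put
$$\alpha=\Gamma'(s)\,dt,\qquad \theta=q_1\,ds+(q_2+\Gamma(s)q_1)\,dt,\qquad
\theta^j=\la p_j,\theta\ra,\qquad \nu=\theta^1\wedge\theta^2=\rho\,ds\wedge dt .$$
Then $d\theta+\alpha\wedge\theta=0$ and $d\alpha+\alpha\wedge\alpha=K\nu$, where
$K=\Gamma''/\rho$. Choose $w_k=p_1\wedge y_k+p_2\wedge z_k\in W$ so that the $y_k\wedge z_k$ form a
basis of $\beta(W)$. By \eqref{key}, there are unique functions $c_k(s)$ with
\begin{equation}\label{ck}
K_E=-\sum_kc_k\,y_k\wedge z_k .
\end{equation}
Let $M=I\times\Real\times P^\perp$, and let $\xi$ be the projection to $P^\perp$. Put
$$Y_k=\la y_k,\xi\ra,\qquad Z_k=\la z_k,\xi\ra,\qquad \zeta_k=Y_kp_1+Z_kp_2,\qquad
\sigma_k=Y_k\theta^1+Z_k\theta^2,$$
and define
\begin{align*}
\Theta&=\theta+d\xi+\alpha\xi-\tfrac12\sum_kc_k\zeta_k\sigma_k,\\
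\omega_0&=\alpha+\sum_kc_k\big(\sigma_kw_k-\tfrac12(Y_k\,dZ_k-Z_k\,dY_k)\,C\big).
\end{align*}
We have $\la p_j,\Theta\ra=\theta^j$, and $\Theta$ restricts to $d\xi$ on the fibres $P^\perp$. So
$\Theta$ is a coframe. The form $\omega_0$ takes values in $\g_0$.

We compute $d\Theta+\omega_0\wedge\Theta$ modulo $P$-valued multiples of $\nu$, and write $\equiv$
for this congruence. For $\Theta_0=\theta+d\xi+\alpha\xi$ we have
$$d\Theta_0+\alpha\wedge\Theta_0=(K\xi)\,\nu\equiv(K_E\xi)\,\nu .$$
Next,
$w_k\Theta=\theta^1y_k+\theta^2z_k-\la y_k,\Theta\ra p_1-\la z_k,\Theta\ra p_2$. The forms
$\la y_k,\Theta\ra$ and $\la z_k,\Theta\ra$ equal $dY_k$ and $dZ_k$ up to multiples of $ds$ and
$dt$. Therefore
\begin{align*}
\sigma_k\wedge w_k\Theta&\equiv\big((y_k\wedge z_k)\xi\big)\,\nu+d\zeta_k\wedge\sigma_k,\\
d(c_k\zeta_k\sigma_k)&\equiv c_k\big(d\zeta_k\wedge\sigma_k
+\zeta_k(dY_k\wedge\theta^1+dZ_k\wedge\theta^2)\big),\qquad
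\alpha\wedge\zeta_k\sigma_k\equiv0 .
\end{align*}
The $E$-valued terms cancel by \eqref{ck}. Apart from the contribution of $C$, what remains is
$$\sum_k\frac{c_k}2\big(d\zeta_k\wedge\sigma_k-\zeta_k(dY_k\wedge\theta^1+dZ_k\wedge\theta^2)\big)
=\sum_k\frac{c_k}2(Y_k\,dZ_k-Z_k\,dY_k)\wedge(\theta^1p_2-\theta^2p_1).$$
Since $C\Theta=\theta^1p_2-\theta^2p_1$, the last term of $\omega_0$ cancels this sum. Thus
$$d\Theta+\omega_0\wedge\Theta=(\tau_1p_1+\tau_2p_2)\,\nu$$
for some functions $\tau_1,\tau_2$. As
$(\tau_1\theta^1+\tau_2\theta^2)\wedge C\Theta=-(\tau_1p_1+\tau_2p_2)\nu$, the form
$$\omega=\omega_0+(\tau_1\theta^1+\tau_2\theta^2)\,C$$
satisfies \eqref{str}. It takes values in $\g_0$, because $\fc\subset\g_0$.

On the surface $\xi=0$, the forms $\Theta$ and $\omega_0$ pull back to $\theta$ and $\alpha$. So
$\tau_1=\tau_2=0$ there, and $\omega$ pulls back to $\alpha$. Hence
\begin{equation}\label{Om}
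\omega(\partial_s)=0,\qquad \Omega(\partial_s,\partial_t)=\Gamma''(s)\qquad\text{on }\xi=0 .
\end{equation}
Given $X\in\g_0$, take $\Gamma=\gamma(s)X$. The points with $s<0$ are flat, so $X\in\ff(\g)$ by
\eqref{Om}. Thus $\g_0\subset\ff(\g)$.

Alternatively, let $X_1,\dots,X_d$ be a basis of $\g_0$, and take
$\Gamma=\sum_ks^{k+1}X_k/(k+1)!$ on a small interval around $0$. By \eqref{Om}, parallel transport
along the $s$-axis is trivial, and the holonomy algebra contains all $\Gamma''(s)$. So it equals
$\g_0$. The coefficients of this metric are rational functions, which proves the second statement
of the theorem.

\medskip
{\bf Step 2. Blocks.} This step is a coframe version of the Lorentzian construction of \cite{GL}.
We drop the index $i$. By Lemma \ref{Ldec}, $\ell\wedge F\subset\ff(\g)$. For $B\in\cP(\fk)$ and
$y\in F$ put
$$\hat B(y)=B(y)+\ell\wedge\chi(B(y))\in\fw .$$
By Theorem \ref{TLe} these elements span $\fw$ modulo $\ell\wedge F$. So it suffices to show that
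they lie in $\ff(\g)$.

Let $M=V$ with coordinate $\xi$. Put $u=\la\ell,\xi\ra$, $x=\pr_F\xi$, $\gamma=\gamma(u)$, and
$$Z=\tfrac23\gamma B(x)x,\qquad h=-\gamma\la\chi(B(x)),\xi\ra,\qquad
\kappa y=\tfrac13\gamma\big(B(x)y-2B(y)x\big)\quad(y\in F).$$
Then $\kappa y=\gamma B(x)y-\partial_yZ$. The endomorphism $\kappa$ of $F$ is symmetric, because
$$\la\kappa y,y'\ra-\la\kappa y',y\ra
=\tfrac23\gamma\big(\la B(x)y,y'\ra+\la B(y)y',x\ra+\la B(y')x,y\ra\big)=0 .$$
Define an $F$-valued function $\kappa_0$ by
$\la\kappa_0,y\ra=\la\kappa Z,y\ra+\gamma\la\chi(B(y)),\xi\ra$. Put
$$\Theta=d\xi+(Z+h\ell)\,du,\qquad
\omega=\gamma\hat B(x)\,du+\ell\wedge(\kappa\,dx+\kappa_0\,du),$$
where the last wedge is taken in $\Lambda^2V$. Since $\la\ell,Z+h\ell\ra=0$, the form $\Theta$ is a
coframe and $\la\ell,\Theta\ra=du$. The form $\omega$ takes values in $\fw$.

The form $d\Theta+\omega\wedge\Theta$ takes values in $F+\Real\ell$. Its $F$-component is
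$$\big(dZ-\gamma B(x)\,dx+\kappa\,dx\big)\wedge du=0 .$$
Using the symmetry of $\kappa$, we find that its $\ell$-component is
$$\big(dh+\gamma\la\chi(B(x)),d\xi\ra-\la\kappa Z-\kappa_0,dx\ra\big)\wedge du .$$
This vanishes by the definitions of $h$ and $\kappa_0$. So we have a model, and its points with
$u<0$ are flat. Modulo the ideal $\ell\wedge F$ of $\fw$, its curvature is
$\gamma\hat B(dx)\wedge du$. Hence $\hat B(y)\in\ff(\g)$. Theorem \ref{TM} is proved, and with it
Theorems \ref{TB} and \ref{TH}. \qed

\begin{proof}[Proof of Corollary \ref{CB}]
A Berger algebra is a direct sum of weakly-irreducible Berger algebras. Taking products of
manifolds, we may assume that it is weakly-irreducible. If $\min(r,s)\le1$, the statement is known;
see Section \ref{s12}. Let $r=2$ and $s\ge2$. If the algebra is not irreducible, Theorems \ref{TB}
and \ref{TM} apply. Otherwise it appears in Theorem \ref{Tirr}.

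The algebras $\so(2,s)$ and $\fu(1,m)$ are realized by real and complex space forms. The algebras
$\so(2)\oplus\so(1,m)$ and $\so(1,2)$ are realized by the symmetric spaces
$SO_0(3,m)/(SO(2)\times SO_0(1,m))$ and $SL(3,\Real)/SO_0(1,2)$. Finally, $\su(1,m)$ is simple and
contains the decomposable bivector $p\wedge Jp$ for isotropic $p$. So Lemmas \ref{Lglue} and
\ref{Ldec} realize it.
\end{proof}

\chapter{Examples and applications}

In Section \ref{s41} we apply the results to pseudo-K\"ahlerian manifolds. In Section \ref{s42} we
show that Corollary \ref{CB} fails in higher index.

\section{Pseudo-K\"ahlerian manifolds of index 2}\label{s41}

Let $V=\Co^{1,n+1}$ with complex structure $J$, and let $p_2=Jp_1$, $q_2=Jq_1$. Take an orthogonal
decomposition $E=\Co^m\oplus\Co^{n-m}$ and a real form $L_0$ of $\Co^{n-m}$. Let $f_j$ be a basis
of $L_0$ that is orthonormal for the real scalar product. Put
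$$W_L=\{p_1\wedge x+p_2\wedge Jx\mid x\in L\},\quad L=\Co^m\oplus L_0,\qquad
\Xi=J_P+\sum_jf_j\wedge Jf_j ,$$
where $J_P\in\gl(P)$ acts on $P$ as $J$. Under the identification $W_L\simeq L$, the element $\Xi$
acts on $\Co^m$ as $-J$ and on $L_0$ as $\vartheta=\pr_{L_0}\circ J$.

\begin{corol}\label{CK}
A subalgebra of $\fu(1,n+1)$ is the holonomy algebra of a pseudo-K\"ahlerian manifold if and only
if it is a Berger algebra. In particular, for every subalgebra
$\fl\subset\Real\id_P\oplus\Real\,\Xi\oplus\fu(m)$, the algebra $\fl\ltimes(W_L+\fc)$ is the
weakly-irreducible holonomy algebra of a pseudo-K\"ahlerian metric with rational coefficients.
\end{corol}

\begin{proof}
The first statement follows from Corollary \ref{CB} by passing to the universal cover. The space
$\beta(W_L)=\spa\{x\wedge Jx\mid x\in L\}$ contains $\fu(m)$ and $\sum f_j\wedge Jf_j$. So
$\fl\ltimes(W_L+\fc)$ is a core of type 1, and Theorem \ref{TM} applies.

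Suppose that this algebra preserves an orthogonal decomposition of $V$ into two non-zero
non-degenerate subspaces. Since $C$ has rank 2, it vanishes on one of them, which is then a
Euclidean subspace of $P^\perp$. But every vector of $P^\perp\setminus P$ is sent to a non-zero
vector of $P$ by some element of $W_L$. This is a contradiction.
\end{proof}

\noindent{\bf Remark.} The algebras of Corollary \ref{CK} form the first family in the list of
Berger algebras in \cite[Theorem 5.1]{G19}; we use the numbering of the arXiv version. The list of
holonomy algebras in \cite[Theorem 3.1]{G19} omits those with $m<n$ in two situations:
\begin{itemize}
\item $\fl$ has non-zero projection to $\Real\id_P$;
\item $\vartheta\ne0$ and $\fl$ has non-zero projection to $\Real\,\Xi$.
\end{itemize}
Corollary \ref{CK} shows that all of these must be added. Those with $\vartheta=0$ were in the
original list of \cite{G06}, and those with $\vartheta\neq0$ are in neither list of holonomy
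algebras. The following example can be checked independently of the rest of this paper.

\begin{ex}
Let $n=1$ and $E=\spa\{e,f\}$, where $e$ is a unit vector and $f=Je$. Put
$$D=p_1\wedge q_1+p_2\wedge q_2,\qquad w=p_1\wedge e+p_2\wedge f,\qquad
\g=\spa\{D,w,C\}\subset\fu(1,2).$$
On $\Real^6$, with coordinates $s,t,x,y,v_1,v_2$, consider the forms
\begin{align*}
\theta^1&=ds+\tfrac{s^2}2\,dt,&\theta^e&=dx+\tfrac{s^3}6\,dt,&
\theta_1&=dv_1-\big(sv_1+\tfrac{s^2}2x\big)dt,\\
\theta^2&=dt,&\theta^f&=dy,&\theta_2&=dv_2-\big(sv_2+\tfrac{s^2}2y\big)dt .
\end{align*}
Equation \eqref{str} holds for
\begin{align*}
\Theta&=\theta_1p_1+\theta_2p_2+\theta^ee+\theta^ff+\theta^1q_1+\theta^2q_2,\\
\omega&=\big(sD+\tfrac{s^2}2w\big)dt-\big((v_1+sx)\theta^1+(v_2+sy)\theta^2\big)C .
\end{align*}
Along the $s$-axis we have $\omega(\partial_s)=0$, $\Omega(\partial_s,\partial_t)=D+sw$ and
$\Omega(\partial_{v_1},\partial_s)=-C$. Hence the polynomial metric
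$$2\theta^1\theta_1+2\theta^2\theta_2+(\theta^e)^2+(\theta^f)^2$$
is pseudo-K\"ahlerian with holonomy algebra $\g$. Each algebra of \cite[Theorem 3.1]{G19} with
$n=1$ either contains the three-dimensional Heisenberg algebra or has only elements with imaginary
eigenvalues. The algebra $\g$ has neither property.
\end{ex}

\section{A Berger algebra that is not a holonomy algebra}\label{s42}

We extend the scalars of a symmetric space to an algebra with nilpotent elements. Such algebras of
parallel endomorphisms were studied by Ch.~Boubel \cite{Bou}.

Let $\AA=\Real[x,y]/(xy,\,x^2-y^2)$. It has the basis $1,x,y,z$, where $z=x^2$, and the maximal
ideal $\fm=\spa\{x,y,z\}$. Let $\tau:\AA\to\Real$ be the coefficient of $z$. The form $\tau(ab)$
has signature $(1,3)$, so $V=\Real^5\otimes\AA$ has signature $(5,15)$. Let $\fs\subset\so(5)$ be
the irreducible copy of $\so(3)$.

\begin{theorem}
The subalgebra $\g=\fs\otimes\fm\subset\so(5,15)$ is a Berger algebra, but it is not a holonomy
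algebra.
\end{theorem}

\begin{proof}
Let $R_0\in\cR(\fs)$ be the curvature tensor of $SU(3)/SO(3)$. It is invariant and has image
$\fs$. The module $S^2\fs$ is the sum of a trivial module and an irreducible one of dimension 5.
The Bianchi map $S^2\fs\to\Lambda^4\Real^5$ is non-zero, since the non-zero elements of $\fs$ have
rank 4. Hence $\cR(\fs)=\Real R_0$. We extend $R_0$ to $V$ by $\AA$-bilinearity.

Let $R\in\cR(\g)$ and $a\in\AA$. Multiplication by $a$ is self-adjoint and commutes with $\g$. So
\eqref{sym} gives $R(au,v)=R(u,av)$. Put $\Delta(u,v,w)=R(au,v)w-aR(u,v)w$. The Bianchi identities
for $(au,v,w)$ and $(u,v,w)$ give $\Delta(u,v,w)=-\Delta(w,u,v)$. Applying this three times, we get
$\Delta=0$. Thus $R$ is $\AA$-bilinear, and therefore
$$\cR(\g)=\{aR_0\mid a\in\fm\}.$$
The image of $aR_0$ is $\fs\otimes a\AA$. These images span $\g$, so $\g$ is a Berger algebra. Each
of them has dimension at most 6, while $\dim\g=9$.

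Suppose that $\g$ is the holonomy algebra of a manifold. At any point, in a suitable frame, we have
$\nabla_wR=\lambda(w)R_0$ for a real linear map $\lambda:V\to\fm$. The second Bianchi identity reads
$$\lambda(w)R_0(u,v)+\lambda(u)R_0(v,w)+\lambda(v)R_0(w,u)=0 .$$
For $u,v,w\in\Real^5$ it says that each real component of $\lambda|_{\Real^5}$ has zero exterior
product with the 2-forms in $\fs$. These have rank 4, so $\lambda|_{\Real^5}=0$. Taking
$u,v\in\Real^5$ and arbitrary $w$, we then get $\lambda=0$. Hence $\nabla R=0$, and the holonomy
algebra is the image of a single element of $\cR(\g)$. This contradicts the count of dimensions.
\end{proof}

\end{document}
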